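\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\SH}{\op{SH}}
\newcommand{\CH}{\op{CH}}
\newcommand{\HH}{\op{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\et}{\text{\rm\'et}}

\begin{document}

\title{A converse in \texorpdfstring{$\mathbb{A}^1$}{A1} to the theorem of Andreotti and Frankel}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $Z$ be a smooth quasi-projective variety of dimension $d$ over an algebraically closed field in which $m$ is invertible. We construct an affine open subset $X\subseteq Z$ and determine the kernel of restriction to $X$ for all $m$-torsion cohomology theories of stable $\A^1$-homotopy theory at once. The only classes lost are those which the affine Lefschetz theorem forces to vanish. In particular, $X$ and $Z$ have the same Chow groups of positive-dimensional cycles modulo $m$. This exhibits Mohan Kumar's examples as instances of a phenomenon present on every variety. As applications, we find in every dimension $d\geq4$ a smooth affine complex variety with infinitely many stably free modules of rank $d-2$, and we extend Koll\'ar's divisibility theorem to the Chow groups of arbitrary smooth projective varieties.
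\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorem of Andreotti and Frankel \cite{AF}, a smooth affine complex variety of dimension $d$ has the homotopy type of a CW complex of dimension at most $d$. Its stably trivial topological vector bundles of rank at least $d/2$ are therefore trivial. Mohan Kumar \cite{MK} discovered that algebraic vector bundles behave differently.

\begin{theorem}[Mohan Kumar]
Over any algebraically closed field, and for any prime $\ell$, there is a smooth affine variety of dimension $\ell+2$ with a non-free stably free module of rank $\ell$.
\end{theorem}

Wendt \cite{Wendt} traced these modules to torsion classes in Milnor K-cohomology, which lie in a range where singular cohomology vanishes. The classes exist because of a special hypersurface at infinity, given by iterated norm forms. This raises a general question: \emph{which torsion classes in $\A^1$-homotopy theory can live on an affine variety of dimension $d$?}

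We answer this question for all stable cohomology theories and all classes coming from smooth quasi-projective $d$-folds. We write $S^{a,b}=S^{a-b}\wedge\mathbb{G}_{\op{m}}^{\wedge b}$ for the motivic sphere of dimension $a$ and weight $b$.

\begin{theorem}
\label{thm:main}
Let $k$ be an algebraically closed field, let $m$ be a positive integer invertible in $k$, and let $Z$ be a smooth quasi-projective $k$-variety of dimension $d\geq1$. There is a dense affine open subset $X\subseteq Z$ such that, for every $E\in\SH(k)$ with $m\cdot\op{id}_E=0$ and every class $\alpha\colon\Sigma^\infty Z_+\to E$, the following are equivalent:
\begin{enumerate}
\item $\alpha$ vanishes on $X$;
\item $f^\ast\alpha=0$ for every morphism $f\colon X'\to Z$ from a smooth affine variety of dimension at most $d$;
\item $\alpha$ factors through $C/m$ for a finite cell spectrum $C$ all of whose cells are of the form $S^{a,d}$ with $a>d$.
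\end{enumerate}
If $Z\subseteq\PP^N$ is projective, $X$ can be chosen to be the complement of a hypersurface section.
\end{theorem}

We call such an $X$ an \emph{$m$-universal} affine open subset. The implication from (3) to (2) is the motivic form of the Andreotti--Frankel theorem, and it follows from known results. The new assertion is the converse, from (1) to (3). Applied to $Z\times\A^r$, the theorem also describes the classes which vanish on all smooth affine varieties of dimension at most $d+r$. For the most familiar theories it gives the following.

\begin{corollary}
\label{cor:motivic}
Let $X\subseteq Z$ be $m$-universal.
\begin{enumerate}
\item The restriction $\HH^{a,b}(Z,\Z/m)\to\HH^{a,b}(X,\Z/m)$ is injective unless $b\geq d$ and $a>d$, in which case its target is zero.
\item $\CH^i(Z)/m\cong\CH^i(X)/m$ for all $i<d$.
\item The restriction $\HH^i(Z,\mathbf{K}^{\op{M}}_j/m)\to\HH^i(X,\mathbf{K}^{\op{M}}_j/m)$ is injective for $j\neq d$.
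\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:main} has two ingredients. The first replaces Mohan Kumar's norm forms: for \emph{any} finite cover of $\PP^N$ there is a hypersurface all of whose scheme-theoretic points lift to the cover, up to inseparability. This is deduced from the Artin--Schreier theorem in Section~\ref{sec:geometry}. The second, proved in Section~\ref{sec:covers}, says that finite covers annihilate every torsion cohomology theory which vanishes on a point. In Section~\ref{sec:universal} we combine the two, and apply the result to a theory built from the Spanier--Whitehead dual of $Z$.

Our first application returns to projective modules. On a smooth affine complex $d$-fold, stably free modules of rank at least $d-1$ are free, by the theorems of Bass, Suslin \cite{Suslin} and Fasel--Rao--Swan \cite{FRS}. One rank lower, even finiteness fails, and it does so in every possible dimension.

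\begin{theorem}
\label{thm:stablyfree}
For every $d\geq4$ there is a smooth affine complex variety of dimension $d$ with infinitely many pairwise non-isomorphic stably free modules of rank $d-2$.
\end{theorem}

The second application concerns the divisor at infinity.

\begin{theorem}
\label{thm:hypersurface}
Let $k$ be an uncountable algebraically closed field in which $m$ is invertible, and let $Y\subseteq\PP^N$ be a smooth projective variety of dimension $d\geq2$. There is an integer $e\geq1$ such that a very general hypersurface section $D\subset Y$ of any degree divisible by $e$ has the following properties:
\begin{enumerate}
\item the class of every positive-dimensional closed subvariety of $D$ is divisible by $m$ in the Chow group of $Y$;
\item for every closed subset $V\subseteq D$ and every $j>\dim V$, the restriction $\HH^j_\et(Y,\Z/m)\to\HH^j_\et(V,\Z/m)$ is zero.
\end{enumerate}
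\end{theorem}

For $Y=\PP^d$, part (1) is the divisibility phenomenon found by Koll\'ar \cite{Kollar}. His method was applied to other particular varieties and classes in \cite{SV,Totaro13,AFH}. For general $Y$, a conjecture of Nori and Totaro \cite[Conjecture 3.2.3]{AFH} predicts that positive-dimensional cycles on a very general, sufficiently ample $D$ are restrictions of cycles on $Y$. We do not prove that conjecture. Part (1) establishes what it predicts for the Chow groups of $Y\setminus D$, modulo $m$ and in sufficiently divisible degrees. Part (2) implies that for $j<\dim D$, no nonzero class in $\HH_j(D,\Z/m)$ is supported on an algebraic subset of dimension less than $j$.

Several ideas below have earlier sources. Producing a hypersurface as the image of a general divisor under a finite map is Koll\'ar's device. Annihilation of cohomology by finite covers goes back to Artin \cite{Artin} and Bhatt \cite{Bhatt}, and rigidity for torsion motivic spectra on non-noetherian schemes is studied in \cite{EHIK}. The nilpotence argument in Section~\ref{sec:universal} is modelled on descendability \cite{Mathew}. Reduced powers were used to detect stably free modules by Raynaud \cite{Raynaud}.

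\section{Recollection on stable \texorpdfstring{$\mathbb{A}^1$}{A1}-homotopy theory}
\label{sec:prelims}

Throughout, $k$ is algebraically closed of exponential characteristic $p$, and $m$ is prime to $p$. Varieties are integral, and all schemes are quasi-compact and separated over $k$. We invert $p$ in all stable motivic homotopy categories $\SH(T)$ without changing the notation. This has no effect on maps into a spectrum killed by $m$. A \emph{torsion spectrum} is an object of $\SH(k)$ whose identity is killed by an integer prime to $p$. We omit $\Sigma^\infty$, write $E/m$ for the cofibre of multiplication by $m$, and set $\pi_{a,b}E=[S^{a,b},E]$.

A \emph{finite cell spectrum of weight $b$} is a finite iterated extension of spheres $S^{a,b}$, which are called its cells. Such spectra form a stable subcategory of compact objects. Every object in the localizing subcategory generated by $S^{0,b}$ is a filtered colimit of them.

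\subsection{Functoriality, duality and rigidity}

For $F\in\SH(k)$ and a $k$-scheme $T$, we write $F_T$ for the pullback of $F$, and $F(T)$ for the spectrum of maps $\one_T\to F_T$. On schemes of finite type we freely use the six operations, including localization, proper base change, the projection formula and homotopy purity \cite{Ayoub,CD}. For a smooth variety $f\colon Z\to\op{Spec}k$, the object $f^!\one$ is the Thom spectrum of the tangent bundle, and $f_!f^!\one\simeq Z_+$. We also need the following facts.

\begin{enumerate}
\item[(F1)] The functor $T\mapsto F(T)$ is a Nisnevich sheaf, and it takes cofiltered limits with affine transition maps to colimits \cite[Appendix C]{Hoyois}.
\item[(F2)] Pullback along a universal homeomorphism is an equivalence \cite[Theorem 2.1.1]{EK}.
\item[(F3)] If $Z$ is a smooth variety, then $Z_+$ is strongly dualizable, by Riou's appendix to \cite{LYZ}.
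\item[(F4)] If $Z$ is a smooth variety, then $\pi_{a,b}(Z_+)=0$ for $a<b$ \cite{MorelConn}.
\item[(F5)] If $F$ is a torsion spectrum and $x$ is a closed point of a smooth variety $U$, then $F(\op{Spec}\mathcal{O}^h_{U,x})\simeq F(\op{Spec}k)$ \cite[Theorem 1.2]{AD}.
\end{enumerate}

\subsection{Affine vanishing for spheres}

The Beilinson--Lichtenbaum theorem \cite{Voevodsky} identifies the motivic complex $\Z/m(b)$ with $\tau_{\leq b}R\epsilon_\ast\mu_m^{\otimes b}$, where $\epsilon$ is the map from the \'etale site to the Zariski site. Together with Artin's affine vanishing theorem, it shows that a smooth affine variety $X'$ of dimension at most $d$ satisfies
\begin{equation}
\label{eq:artin}
\HH^{a,b}(X',\Z/m)=0\qquad\text{for }a>d,\ b\geq d.
\end{equation}
The slice filtration transfers this to cohomotopy.

\begin{lemma}
\label{lem:artin}
If $X'$ is a smooth affine variety of dimension at most $d$ and $a>d$, then $[X'_+,S^{a,d}/m]=0$.
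\end{lemma}

\begin{proof}
Put $G=S^{a,d}/m$, and let $f_bG$ and $s_bG$ be its effective covers and slices. The $t$-th slice of the sphere is a sum of spectra $\Sigma^{2t-s,t}\op{H}A_{s,t}$ with $0\leq s\leq t$, where $A_{s,t}$ is a finitely generated $\Z[1/p]$-module \cite[Theorem 2.12]{RSO}. Thus each $s_bG$ with $b\geq d$ is a finite extension of spectra $\Sigma^{a',b}\op{H}\Z/m'$ with $a'\geq a$ and $m'\mid m$. By \eqref{eq:artin}, $[X'_+,s_bG]=0$. Since $G=f_dG$, the map $[X'_+,f_bG]\to[X'_+,G]$ is surjective for all $b\geq d$.

By Levine's convergence theorem \cite[Theorem 7.3]{Levine}, the slice filtration on each homotopy sheaf of each $f_bG$ is finite and separated at every stalk. Given $b$, we can therefore find $b'$ such that $f_{b'}G\to f_bG$ is zero on the weight zero homotopy sheaves of degrees $0,\dots,d$ at the generic point of $X'$. These sheaves are unramified, and their Zariski and Nisnevich cohomology agree \cite{Morel}. So the map is zero on their cohomology over $X'$. By the descent spectral sequence, a composite of $d+1$ such maps is zero on $[X'_+,-]$. The surjection above is thus zero for large $b$.
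\end{proof}

\section{Geometric construction: hypersurfaces which split a cover}
\label{sec:geometry}

Fix $N\geq1$. By a \emph{finite cover} we mean a finite surjective morphism $V\to\PP^N$. A point $y\in\PP^N$, not necessarily closed, \emph{splits in $V$} if it has a preimage $v$ such that $\kappa(v)/\kappa(y)$ is purely inseparable. In characteristic zero this means $\kappa(v)=\kappa(y)$.

We first show that lifting to a large cover after an extension of bounded degree is as good as splitting in a given cover.

\begin{lemma}
\label{lem:AS}
Let $V\to\PP^N$ be a finite cover and let $C\subseteq\PP^N$ be closed. There is a finite cover $W\to\PP^N$ with the following property: if $y\in C$ has a preimage $w\in W$ with $[\kappa(w):\kappa(y)]_{\op{sep}}\leq N$, then $y$ splits in $V$.
\end{lemma}

\begin{proof}
We use noetherian induction on the reduced scheme $C$, the empty case being trivial. Let $\eta$ be a generic point of $C$, and let $\Gamma$ be the absolute Galois group of $\kappa(\eta)$. No field containing $k$ is real closed, so $\Gamma$ is torsion-free by the Artin--Schreier theorem.

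Choose a finite Galois extension $L_1/\kappa(\eta)$ such that $V_\eta$ has a point over a finite purely inseparable extension of $L_1$. Let $\Gamma_1\subseteq\Gamma$ be the corresponding subgroup. The set $\{\gamma^{N!}\mid\gamma\notin\Gamma_1\}$ is compact and does not contain $1$. Hence there is an open normal subgroup $\Gamma_2$ of $\Gamma$, contained in $\Gamma_1$, such that
\begin{equation}
\label{eq:power}
\gamma^{N!}\in\Gamma_2\quad\Longrightarrow\quad\gamma\in\Gamma_1.
\end{equation}
Let $L_2$ be its fixed field. Over a small integral open neighbourhood $S$ of $\eta$ in $C$, the fields $L_i$ spread out to finite \'etale Galois covers $S_2\to S_1\to S$, with $S_i/S$ having group $\Gamma/\Gamma_i$. We may also assume that $S_1\to\PP^N$ lifts to $V$ after composition with a finite universal homeomorphism $S_1'\to S_1$.

Suppose that $y\in S$ has a preimage in $S_2$ of degree at most $N$. Its decomposition group in $\Gamma/\Gamma_2$ has order at most $N$, so by \eqref{eq:power} it has trivial image in $\Gamma/\Gamma_1$. Thus $y$ has a $\kappa(y)$-rational preimage in $S_1$, and it splits in $V$.

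It remains to extend $S_2$ to a cover of $\PP^N$. Write $L_2=\kappa(\eta)[t]/(\overline{P})$ with $\overline{P}$ monic, and lift $\overline{P}$ to a monic polynomial $P$ over an affine open neighbourhood $U$ of $\eta$ in $\PP^N$. By Zariski's main theorem, $\op{Spec}\mathcal{O}(U)[t]/(P)\to U$ is the restriction of a finite cover $W_1\to\PP^N$. After shrinking $S$, we have $W_1\times_{\PP^N}S\cong S_2$. Let $W_2$ be a cover given by the induction hypothesis for $C\setminus S$. Then $W=W_1\times_{\PP^N}W_2$ has the required property.
\end{proof}

\begin{proposition}
\label{prop:split}
For every finite cover $V\to\PP^N$ there is a hypersurface $D\subset\PP^N$ all of whose points split in $V$.
\end{proposition}

\begin{proof}
Take $W$ as in Lemma~\ref{lem:AS} for $C=\PP^N$. We may replace $W$ by a reduced irreducible component which dominates $\PP^N$. Choose a projective embedding of $W$.

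The scheme of $(N+1)$-tuples of distinct points of $W$ lying in a common fibre is quasi-finite over $\PP^N$, so it has dimension at most $N$. Vanishing on such a tuple imposes $N+1$ independent conditions on forms of degree $N$. Consequently a general form of degree $N$ vanishes on none of the tuples. Its zero locus $H\subset W$ has pure dimension $N-1$, and every geometric fibre of $H\to\PP^N$ has at most $N$ points.

Let $D$ be the image of $H$. It is a hypersurface, and each of its points has a preimage in $W$ of separable degree at most $N$. Each of its points therefore splits in $V$.
\end{proof}

\section{Cohomological input: torsion classes on finite covers}
\label{sec:covers}

In this section $F$ is a torsion spectrum with $F(\op{Spec}k)=0$. Equivalently, $\pi_{a,0}F=0$ for all $a$; nothing is assumed in other weights. We show that $F$ vanishes on schemes such as the absolute integral closure of a variety. Rigidity is only available on smooth varieties, so we begin there.

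\begin{lemma}
\label{lem:smooth}
Let $W$ be smooth of finite type over $k$. Let $T$ be a scheme of finite Krull dimension whose residue fields are all algebraically closed. For every morphism $\pi\colon T\to W$, the map $F(W)\to F(T)$ is zero.
\end{lemma}

\begin{proof}
Let $\mathscr{F}$ be the restriction of $F$ to the small Nisnevich site of $W$. For $U$ \'etale over $W$, (F5) shows that each element of $\pi_aF(U)$ vanishes on an \'etale neighbourhood of every closed point, and hence on an \'etale cover of $U$. So the colimit of $\mathscr{F}$ over the \'etale neighbourhoods of any geometric point is zero.

By the assumption on residue fields, every Nisnevich stalk of the inverse image $\pi^{-1}\mathscr{F}$ is such a colimit. The Nisnevich topos of $T$ is hypercomplete because $T$ has finite Krull dimension \cite[Theorem 3.18]{CM}. It follows that $\pi^{-1}\mathscr{F}=0$. The map $F(W)\to F(T)$ factors through the global sections of this sheaf.
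\end{proof}

\begin{lemma}
\label{lem:excision}
Let $W$ be of finite type over $k$, and let $j\colon U\to W$ be an open immersion with closed complement $B$. Let $T'\to T$ be a morphism of $W$-schemes, each of which admits an integral $W$-morphism to a proper $W$-scheme. If $T'_U\cong T_U$ via this morphism and $F(T_B)=F(T'_B)=0$, then $F(T)\simeq F(T')$.
\end{lemma}

\begin{proof}
The morphism $\pi\colon T\to W$ is a cofiltered limit of proper morphisms $\pi_\lambda\colon T_\lambda\to W$ with finite transition maps. Testing on compact generators and using (F1), we obtain $\pi_\ast F_T\simeq\op{colim}\pi_{\lambda\ast}F_{T_\lambda}$. By proper base change, the formation of $\pi_\ast F_T$ commutes with restriction to $U$ and to $B$. The localization sequence now identifies the fibre of $F(T)\to F(T_B)$ with the spectrum of maps $\one_W\to j_!\pi_{U\ast}F_{T_U}$. The same holds for $T'$, naturally, and the two fibres agree.
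\end{proof}

\begin{proposition}
\label{prop:acyclic}
Let $T\to W$ be an integral morphism with $W$ of finite type over $k$. If all residue fields of $T$ are algebraically closed, then $F(T)=0$.
\end{proposition}

\begin{proof}
We use induction on $n=\dim W$, starting with the empty scheme. Let $\xi\in\pi_aF(T)$. By (F1), after replacing $W$ by a finite $W$-scheme, we may assume that $\xi$ comes from $W$. By (F2) we may assume that $W$ and $T$ are reduced.

Let $T_\eta=\op{Spec}R$ be the part of $T$ over the generic points of $W$. Its underlying space is profinite, and its local rings are algebraically closed fields. Every surjective finitely presented morphism to $T_\eta$ has a section: a section at a point spreads to a neighbourhood, and these neighbourhoods can be refined to a finite partition. In particular, every nonconstant monic polynomial over $R$ has a root. The same is true on each affine open subset of $T_\eta$.

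For a morphism from $T_\eta$ to a finite type scheme $W'$, let $\nu(W')$ be the relative normalization of $W'$ in $T_\eta$. Over each affine open of $W'$, its coordinate ring is integrally closed in a ring in which all nonconstant monic polynomials have roots. It therefore has this property itself. Thus $\nu(W')\to W'$ is integral and all residue fields of $\nu(W')$ are algebraically closed.

We first compare $T$ with $\nu(W)$. For a dense affine open $U\subseteq W$, let $\nu_U$ be the relative normalization of $W$ in $T_U$. The natural morphism $\nu_U\to T$ is integral, so $\nu_U$ has algebraically closed residue fields, and it is an isomorphism over $U$. Since $\dim(W\setminus U)<n$, the induction hypothesis and Lemma~\ref{lem:excision} give $F(T)\simeq F(\nu_U)$. As $\nu(W)=\lim_U\nu_U$, we obtain $F(T)\simeq F(\nu(W))$.

Next, let $h\colon W'\to W$ be the disjoint union of smooth alterations of the irreducible components of $W$, which exist by \cite{deJong}. By the second paragraph, $T_\eta\to W$ lifts to $W'$. This gives a $W$-morphism $\nu(W')\to\nu(W)$. It is an isomorphism over a dense open $U\subseteq W$ over which $h$ is finite. Both $W\setminus U$ and $W'\setminus h^{-1}(U)$ have dimension less than $n$. The induction hypothesis and Lemma~\ref{lem:excision} apply again, and yield
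\[
F(T)\simeq F(\nu(W))\simeq F(\nu(W')).
\]
The image of $\xi$ on the right comes from the smooth scheme $W'$. It vanishes by Lemma~\ref{lem:smooth}.
\end{proof}

\section{Universal affine open subsets}
\label{sec:universal}

\subsection{Vanishing along a hypersurface}

Let $F$ again be a torsion spectrum with $F(\op{Spec}k)=0$. Let $\mathscr{T}_F\subseteq\SH(\PP^N)$ be the thick subcategory generated by the objects $g_\ast F_W$, for all finite morphisms $g\colon W\to\PP^N$. By localization, it contains $s_!F_S$ for every immersion $s\colon S\to\PP^N$. By base change and the projection formula, it is stable under smashing with $g_\ast\one$ for finite $g$.

\begin{proposition}
\label{prop:vanishing}
For every $B\in\mathscr{T}_F$ and every morphism $\xi\colon\one\to B$, there is a hypersurface $i\colon D\hookrightarrow\PP^N$ with $i^\ast\xi=0$.
\end{proposition}

\begin{proof}
Fix an algebraic closure of $k(\PP^N)$, and let $g_V\colon V\to\PP^N$ run through the normalizations of $\PP^N$ in its finite subextensions. Their limit $\PP^+$ has algebraically closed residue fields. So does $W\times_{\PP^N}\PP^+$ for any $W$ finite over $\PP^N$. By Proposition~\ref{prop:acyclic}, the equality
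\[
\op{colim}_V\,[\one,B'\wedge g_{V\ast}\one]=0
\]
holds for all shifts of the generators of $\mathscr{T}_F$, and hence for all $B'\in\mathscr{T}_F$.

Thus $\xi$ becomes zero in $B\wedge g_{1\ast}\one$ for some finite cover $g_1\colon V_1\to\PP^N$. Let $\varepsilon_1\colon I_1\to\one$ be the fibre of $\one\to g_{1\ast}\one$. Then $\xi$ lifts to $B\wedge I_1$, which lies in $\mathscr{T}_F$ again. Repeating this $N$ times, we find finite covers $g_r\colon V_r\to\PP^N$, with fibres $\varepsilon_r\colon I_r\to\one$, such that $\xi$ factors through
\[
\op{id}\wedge\varepsilon_1\wedge\dots\wedge\varepsilon_N\colon B\wedge I_1\wedge\dots\wedge I_N\to B.
\]
Apply Proposition~\ref{prop:split} to the fibre product of the $V_r$. We obtain a hypersurface $D$ whose points split in every $V_r$.

We claim that $\varepsilon_1\wedge\dots\wedge\varepsilon_r$ vanishes on every reduced closed subscheme $C\subseteq D$ of dimension less than $r$. For $r=N$ and $C=D$, this proves the proposition. For $r=0$ the scheme $C$ is empty, so let $r\geq1$ and work in $\SH(C)$.

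The generic points of $C$ split in $V_r$. Over some dense open $j\colon C_0\to C$, the pullback of $V_r$ therefore contains a closed subscheme which maps to $C_0$ by a universal homeomorphism. By (F2), the map $\one\to g_{r\ast}\one$ is split injective on $C_0$, and so $j^\ast\varepsilon_r=0$. By induction, $\varepsilon_1\wedge\dots\wedge\varepsilon_{r-1}$ vanishes on $C\setminus C_0$, so it factors through $j_!\one\to\one$. Hence $\varepsilon_1\wedge\dots\wedge\varepsilon_r$ factors through
\[
j_!\one\wedge I_r\simeq j_!j^\ast I_r\to\one.
\]
This map is adjoint to $j^\ast\varepsilon_r=0$, which proves the claim.
\end{proof}

\subsection{The collapse map}

For an open subset $X\subseteq Z$, let $\rho\colon Z_+\to Z/X$ be the map to the cofibre of $X_+\to Z_+$. Every class vanishing on $X$ factors through $\rho$, so it suffices to understand this one map.

\begin{proposition}
\label{prop:collapse}
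Let $Z$ be a smooth variety of dimension $d\geq1$, and let $u\colon Z\to\PP^N$ be an immersion. There is a hypersurface $D\not\supseteq Z$ such that, for $X=Z\setminus D$, the reduction of $\rho$ modulo $m$ factors as
\[
Z_+\to C/m\to(Z/X)/m,
\]
where $C$ is a finite cell spectrum with cells $S^{a,d}$, $a>d$.
\end{proposition}

\begin{proof}
Put $M=Z_+$, and denote duals, which exist by (F3), by $(-)^\vee$. The inclusion of the localizing subcategory generated by $S^{0,-d}$ has a right adjoint. It provides a cofibre sequence
\[
L\to M^\vee/m\to G
\]
with $L$ in this subcategory and $\pi_{a,-d}G=0$ for all $a$. The spectrum $G$ is the value of an exact functor on $M^\vee/m$, so it is killed by $m^2$. Thus $F=\Sigma^{2d,d}G$ is a torsion spectrum with $F(\op{Spec}k)=0$.

Let $f$ and $q$ be the structure morphisms of $Z$ and $\PP^N$, and set
\[
B=u_!f^!\one\wedge q^\ast G.
\]
Stratify $Z$ by locally closed subsets $S$ over which its tangent bundle is trivial. By localization, $B$ is a finite extension of the objects $s_!F_S$, where $s\colon S\to\PP^N$ is the inclusion. So $B\in\mathscr{T}_F$. The projection formula gives $q_\ast B\simeq M\wedge G$. For a hypersurface $i\colon D\to\PP^N$ and $X=Z\setminus D$, it identifies $q_\ast B\to q_\ast i_\ast i^\ast B$ with $\rho\wedge\op{id}_G$.

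The coevaluation of $M$ yields a map
\[
\one\to M\wedge M^\vee\to M\wedge G,
\]
and we apply Proposition~\ref{prop:vanishing} to its adjoint $\xi\colon\one\to B$. We obtain a hypersurface $D$ for which the composite $\one\to(Z/X)\wedge G$ is zero. If $D\supseteq Z$, then $\xi=0$, and any other hypersurface will do. So we may assume that $X$ is dense.

By duality, the composite
\[
(Z/X)^\vee\xrightarrow{\rho^\vee}M^\vee\to M^\vee/m\to G
\]
is zero. Hence $(Z/X)^\vee\to M^\vee/m$ factors through $L$. Its source is compact, so it factors through a finite cell spectrum of weight $-d$. Dualizing back, we see that the composite $M\wedge(\one/m)^\vee\to M\to Z/X$ factors through a finite cell spectrum $C_0$ of weight $d$.

We still have to remove the cells of low dimension. By (F4), $[S^{a,d},S^{a',d}]=0$ for $a<a'$. The cells of $C_0$ can therefore be attached in order of increasing dimension. This gives a cofibre sequence $C'\to C_0\to C$, where $C'$ has cells $S^{a,d}$ with $a\leq d$ and $C$ has cells $S^{a,d}$ with $a>d$. On the other hand, we can stratify $Z\setminus X$ by smooth varieties $S$ with trivial normal bundle in $Z$. By purity, $Z/X$ is then a finite extension of spectra $\Sigma^{2c,c}S_+$ with $c\geq1$. So (F4) gives $\pi_{a,d}(Z/X)=0$ for $a\leq d$, and $[C',Z/X]=0$.

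The map $C_0\to Z/X$ thus factors through $C$. The adjoint of the resulting factorization $M\wedge(\one/m)^\vee\to C\to Z/X$ is the one we want.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a projective closure of $Z$ and blow up its boundary. This provides an immersion $u\colon Z\to\PP^N$ which is an affine morphism. If $Z$ is projective, we use the given embedding. The open subset $X$ of Proposition~\ref{prop:collapse} is the preimage of $\PP^N\setminus D$, so it is affine.

Assume (1). Then $\alpha$ factors through $\rho$, so its reduction $Z_+\to E/m$ factors through $C/m$. Since $m$ kills $E$, the map $E\to E/m$ has a retraction, and (3) follows. Condition (3) implies (2) by Lemma~\ref{lem:artin}, because $C/m$ is a finite extension of spectra $S^{a,d}/m$ with $a>d$. Finally, (1) is a special case of (2).
\end{proof}

\subsection{Motivic cohomology and Chow groups}

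All cells of $C/m$ have weight $d$ and dimension greater than $d$. Theorem~\ref{thm:main} therefore has the following consequence.

\begin{corollary}
\label{cor:injective}
Let $X\subseteq Z$ be $m$-universal. If $E$ is killed by $m$ and $\pi_{a,d}E=0$ for all $a>d$, then $[Z_+,E]\to[X_+,E]$ is injective. \qed
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:motivic}]
For $E=\Sigma^{a,b}\op{H}\Z/m$ we have $\pi_{a',d}E=\HH^{a-a',b-d}(k,\Z/m)$. As $k$ is algebraically closed, this vanishes unless $a'=a$ and $b\geq d$. Part (1) follows from Corollary~\ref{cor:injective} and \eqref{eq:artin}. It implies part (2), since restriction of Chow groups to an open subset is surjective.

For part (3), use the suspension $E$ of the homotopy module $\mathbf{K}^{\op{M}}_\ast/m$ which represents $\HH^i(-,\mathbf{K}^{\op{M}}_j/m)$. Among the groups $\pi_{a',d}E$, the only one which can be nonzero is $\op{K}^{\op{M}}_{j-d}(k)/m$, and this vanishes for $j\neq d$.
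\end{proof}

\begin{remark}
Take $Z=\PP^n\times\mathbb{G}_{\op{m}}^r\times\A^1$ and $m>1$. Part (3) gives a smooth affine rational variety $X$ of dimension $n+r+1$ with $\HH^n(X,\mathbf{K}^{\op{M}}_{n+r}/m)\neq0$. Classes of this kind were sought in \cite[Remark 3.3]{Wendt}.
\end{remark}

\section{Stably free modules: infinitely many in the critical rank}
\label{sec:stablyfree}

Fix $n\geq2$ and a prime $\ell\leq n$ which is invertible in $k$ and does not divide $n+1$. In characteristic zero, any prime divisor of $n$ will do. All motivic cohomology in this section has coefficients in $\Z/\ell$.

\subsection{An invariant of stably free modules}

Let $\op{P}^1$ be the first motivic reduced power, with $\op{P}^1=\op{Sq}^2$ if $\ell=2$. It is induced by a map of spectra \cite{HKO}. For a smooth variety $Z$, put
\[
\Phi(Z)=\op{coker}\left(\op{P}^1\colon\HH^{2n+3-2\ell,\,n+2-\ell}(Z)\to\HH^{2n+1,\,n+1}(Z)\right).
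\]
Let $\iota_{r}\in\HH^{2r-1,r}(\A^r\setminus\{0\})$ be the fundamental class of $\A^r\setminus\{0\}\simeq S^{2r-1,r}$. A morphism $v\colon Z\to\A^{n+1}\setminus\{0\}$ in the unstable $\A^1$-homotopy category has an invariant $[v]\in\Phi(Z)$, the class of $v^\ast\iota_{n+1}$.

On a smooth affine variety $X=\op{Spec}A$, every such morphism is represented by a unimodular row of length $n+1$, cf.~\cite[\S4.2]{AHW}. The kernel of the row is a stably free $A$-module $P_v$ of rank $n$.

\begin{lemma}
\label{lem:invariant}
If $v,w$ are unimodular rows over $A$ with $P_v\cong P_w$, then $[v]=[w]$ in $\Phi(X)$.
\end{lemma}

\begin{proof}
An isomorphism of the kernels gives $g\in\op{GL}_{n+1}(A)$ with $w=vg$. Let
\[
\mu\colon(\A^{n+1}\setminus\{0\})\times\op{GL}_{n+1}\to\A^{n+1}\setminus\{0\}
\]
be the action. The cohomology of its source in bidegree $(2n+1,n+1)$ is
\[
\Z/\ell\cdot\iota_{n+1}\oplus\HH^{2n+1,n+1}(\op{GL}_{n+1}).
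\]
Restricting to the two factors, we find $\mu^\ast\iota_{n+1}=\iota_{n+1}+x_{n+1}$, where $x_{n+1}$ is the pullback of $\iota_{n+1}$ along the first row map. Therefore $w^\ast\iota_{n+1}-v^\ast\iota_{n+1}=g^\ast x_{n+1}$.

The class $x_{n+1}$ is the last of the standard generators $x_j\in\HH^{2j-1,j}(\op{GL}_{n+1})$. These satisfy $\op{P}^1x_j=\pm(j-1)x_{j+\ell-1}$ by \cite{Williams}. For $j=n+2-\ell$ the coefficient is $\pm(n+1)$, which is a unit. Hence $x_{n+1}$ and $g^\ast x_{n+1}$ lie in the image of $\op{P}^1$.
\end{proof}

An affine open subset of $Z$ has much more cohomology than $Z$, so one might expect the image of $\op{P}^1$ to grow and absorb the invariant. Theorem~\ref{thm:main} rules this out because it applies to all spectra.

\begin{proposition}
\label{prop:phi}
Let $Z$ be a smooth quasi-projective variety of dimension $d\geq n+2$, and let $X\subseteq Z$ be $\ell^2$-universal. Then $\Phi(Z)\to\Phi(X)$ is injective. In particular, $\A^1$-homotopy classes $Z\to\A^{n+1}\setminus\{0\}$ with distinct invariants give non-isomorphic stably free modules on $X$.
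\end{proposition}

\begin{proof}
Let $E$ be the cofibre of
\[
\op{P}^1\colon\Sigma^{2n+3-2\ell,\,n+2-\ell}\op{H}\Z/\ell\to\Sigma^{2n+1,\,n+1}\op{H}\Z/\ell.
\]
Then $\Phi(Z)$ is naturally a subgroup of $[Z_+,E]$. The spectrum $E$ is killed by $\ell^2$, and $\pi_{\ast,d}E=0$ because both weights are less than $d$. Now apply Corollary~\ref{cor:injective} and Lemma~\ref{lem:invariant}.
\end{proof}

\begin{remark}
For $Z=(\A^{n+1}\setminus\{0\})\times\A^1$, the first projection generates $\Phi(Z)\cong\Z/\ell$. With $n=\ell$, the proposition recovers Mohan Kumar's theorem for primes invertible in $k$.
\end{remark}

\subsection{Construction of the modules}

\begin{proof}[Proof of Theorem~\ref{thm:stablyfree}]
Put $n=d-2$ and let $\ell$ be a prime divisor of $n$. Let $J$ be a very general principally polarized complex abelian threefold. Totaro \cite[Theorem 3.1]{Totaro16} proved that $\CH^2(J)/\ell$ is infinite. We use the $d$-fold
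\[
Z=J\times(\A^{n-1}\setminus\{0\}).
\]

We first represent cycles on $J$ by maps to a sphere. The space $S^{4,2}$ is $\A^1$-simply connected, with second homotopy sheaf $\mathbf{K}^{\op{MW}}_2$ \cite{Morel}. The obstructions to lifting a class in $\HH^2(J,\mathbf{K}^{\op{MW}}_2)$ through its Postnikov tower lie in cohomological degrees at least $4$, so they vanish. Moreover, there is an exact sequence
\[
\HH^2(J,\mathbf{K}^{\op{MW}}_2)\to\CH^2(J)\to\HH^3(J,\mathbf{I}^3),
\]
where $\mathbf{I}$ is the fundamental ideal of the Witt sheaf. Since $\mathbf{I}^4$ vanishes on a complex threefold, the last group is $\CH^3(J)/2\cong\Z/2$. Thus there is a subgroup $\Lambda\subseteq\CH^2(J)$ of index at most $2$ such that each $\gamma\in\Lambda$ is the pullback of the fundamental class along a morphism $J\to S^{4,2}$ in the $\A^1$-homotopy category. The composite
\[
v_\gamma\colon Z\to S^{4,2}\times S^{2n-3,n-1}\to S^{4,2}\wedge S^{2n-3,n-1}\simeq\A^{n+1}\setminus\{0\}
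\]
satisfies $v_\gamma^\ast\iota_{n+1}=\pm\gamma\times\iota_{n-1}$.

Stably we have $Z_+\simeq J_+\vee\Sigma^{2n-3,n-1}J_+$. Since $\op{P}^1$ is a stable operation, the cokernel of
\[
\op{P}^1\colon\CH^{3-\ell}(J)/\ell\to\CH^2(J)/\ell
\]
is a direct summand of $\Phi(Z)$, and $[v_\gamma]$ is the class of $\pm\gamma$ in this summand. The source is $\op{Pic}(J)/2$, $\Z/3$ or $0$, and is finite in each case. So the classes $[v_\gamma]$ for $\gamma\in\Lambda$ form an infinite set. Proposition~\ref{prop:phi} completes the proof.
\end{proof}

Since $d\leq2(d-2)$, all these bundles are topologically trivial. As in \cite[\S6.1]{Wendt}, they also yield symplectic torsors.

\begin{corollary}
For every $r\geq1$ there is a smooth affine complex variety of dimension $2r+3$ with infinitely many pairwise non-isomorphic $\op{Sp}_{2r}$-torsors whose induced $\op{Sp}_{2r+2}$-torsors are trivial.
\end{corollary}

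\begin{proof}
Take $n=2r+1$ above. In the standard symplectic module $A^{2r+2}$, a unimodular row $v$ is given by pairing with a vector which belongs to a hyperbolic pair. The orthogonal complement $Q_v$ of this pair defines an $\op{Sp}_{2r}$-torsor whose induced $\op{Sp}_{2r+2}$-torsor is trivial. Since $P_v\cong Q_v\oplus A$, infinitely many of the $Q_v$ are non-isomorphic.
\end{proof}

\section{Cycles on very general hypersurfaces}
\label{sec:hypersurfaces}

The complement of a universal affine open subset is a very special divisor. The properties in Theorem~\ref{thm:hypersurface} nevertheless pass from it to a very general one.

\begin{proof}[Proof of Theorem~\ref{thm:hypersurface}]
Let $X=Y\setminus D_0$ be $m$-universal, where $D_0$ is a hypersurface section of degree $e$. We first check both assertions for $D_0$. Assertion (1) follows from Corollary~\ref{cor:motivic}(2).

For assertion (2), let $V\subseteq D_0$ be closed and let $j>\dim V$. Identify $\mu_m$ with $\Z/m$. By Poincar\'e duality, we must show that the map
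\[
\HH^{2d-j}_{\et,V}(Y,\Z/m)\to\HH^{2d-j}_\et(Y,\Z/m)
\]
is zero. On the Zariski site of $Y$, the cone of $\Z/m(d-1)\to R\epsilon_\ast\Z/m$ is $\mathscr{H}^d[-d]$, where $\mathscr{H}^d=R^d\epsilon_\ast\Z/m$. The group $\HH^{d-j}_V(Y,\mathscr{H}^d)$ vanishes by the Bloch--Ogus resolution \cite{BO}, because $V$ has codimension greater than $d-j$. Every class in the source above therefore lifts to a motivic class of weight $d-1$ with support in $V$. The image of this lift in $\HH^{2d-j,d-1}(Y,\Z/m)$ vanishes on $X$. It is zero by Corollary~\ref{cor:motivic}(1).

Now fix $c\geq1$ and a Hilbert polynomial of degree $i$. Let $H$ be the scheme of pairs $(D,V)$, where $D$ is a hypersurface section of degree $ce$ and $V\subseteq D$ is a closed subscheme with this Hilbert polynomial. It is projective over the linear system of such $D$.

The class of the $i$-dimensional cycle of $V$ in $\CH_i(Y)/m$ is constant on connected components of $H$, because algebraically trivial cycles form a divisible group. If $i>0$, the locus where this class is nonzero is thus closed. Next, let $\pi$ be the projection from the universal subscheme to $H$. By proper base change, the locus where a given class in $\HH^j_\et(Y,\Z/m)$ restricts nontrivially to $V$ is the support of a section of $R^j\pi_\ast\Z/m$. So it is closed too. There are only finitely many such classes with $j>i$.

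The union of these loci has closed image in the linear system. By the first part of the proof, the image does not contain $cD_0$. As there are countably many Hilbert polynomials, a very general $D$ avoids all these images and satisfies (1) and (2).
\end{proof}

\end{document}
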